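\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bO}{\boldsymbol{\Omega}}

\title{Orbit equivalence for Cantor minimal \\ actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a minimal almost finite system on the Cantor set is orbit
equivalent to an AF relation if and only if it embeds continuously into
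the tail relation $E_0$. This extends the classification of minimal
$\Z^d$-actions to minimal actions of all countable abelian groups, and to
free minimal actions of nilpotent, polycyclic and many other solvable groups.
We also show that the classification fails for general amenable groups.
There is a minimal, uniquely ergodic, essentially free action of a finitely
generated amenable group which is not orbit equivalent to an AF relation,
nor to any free action of any countable group.
\end{abstract}

\section{Introduction}

Throughout this paper $X$ is a Cantor set. Giordano, Matui, Putnam and Skau
\cite{GMPS} classified the minimal actions of finitely generated abelian
groups on $X$ up to orbit equivalence. We study how far their theorem extends
among amenable groups. Let us first fix the terminology.

\begin{df}
An \emph{\'etale relation} on $X$ is an equivalence relation $R$ with a
second countable, locally compact, Hausdorff groupoid topology for which both
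projections $R\to X$ are local homeomorphisms. It is \emph{AF} if it is the
union of an increasing sequence of compact open subrelations.
\end{df}

The orbit relation of a free action of a countable group is \'etale.
The basic AF relation is the relation $E_0$ of eventual equality on
$\{0,1\}^\N$. A relation is \emph{minimal} if all its classes $R[x]$ are dense.

\begin{df}
Two equivalence relations on Cantor sets are \emph{orbit equivalent} if some
homeomorphism carries one onto the other. A relation is \emph{affable} if it
is orbit equivalent to an AF relation.
\end{df}

In ergodic theory, every action of a countable amenable group generates a
hyperfinite relation \cite{OW1,CFW}. The Borel analogue is an open question of
Weiss. It is known for abelian groups \cite{GJ}, locally nilpotent groups
\cite{SS} and polycyclic groups \cite{CJMST}. In topological dynamics, minimal
$\Z$-actions are affable, and minimal affable relations are classified by
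their invariant measures \cite{GPS1}. The main theorem of \cite{GMPS} is that
minimal $\Z^d$-actions and minimal tiling relations of $\R^d$ are affable.
As far as we know, it has remained the most general result of its kind
(compare \cite{Me2,KJ}).

It is a well-known problem whether every minimal action of a countable
amenable group on $X$ is affable, or equivalently orbit equivalent to a
$\Z$-action; see \cite{Me1} for this formulation. Glasner and Liu \cite{GL}
recently showed that such an action always has the same invariant measures as
some minimal homeomorphism, so measures give no obstruction.

We obtain three results, which are stated precisely in Section 2.
\begin{enumerate}
\item[1)] A minimal almost finite system is affable exactly when it embeds
continuously into $E_0$. The main step is an absorption theorem which,
unlike that of Matui \cite{M1}, has no \'etaleness hypothesis. It needs to be
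applied only once.
\item[2)] This condition holds for increasing unions of relations of finite
dynamic asymptotic dimension. We recover the theorem of \cite{GMPS}, and cover
many groups which are infinitely generated or have exponential growth.
\item[3)] The problem above has a negative answer, even for essentially free
and uniquely ergodic actions. The example also answers the continuous
embedding problem of Kang and Jackson \cite[Question 2.10]{KJ} negatively.
\end{enumerate}
The action in 3) is free almost everywhere, but its non-free points are
essential to the proof. We do not settle the problem for actions which are
free at every point. For these, Corollary \ref{free} reduces it to the
existence of a continuous embedding into $E_0$.

The counterexample has three ingredients.

a) If the orbits of a shift action lie in an \'etale relation, then the edges
of the finite Schreier graphs of the group can be labelled by ordinals, so that
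every covering lowers the labels on a separating set of edges (Section 6).

b) A wreath product construction multiplies the size of the ordinals needed
by any prescribed integer (Sections 7 and 8). It rests on the fact that a
product of $N$ smooth measures, each of width about $\sqrt N$, is nearly
invariant when all coordinates move at once. We take this idea from Raz's
counterexample to strong parallel repetition \cite{R}; see also \cite{KORW}.
The number of generators is kept bounded by expanders, as in the degree
reduction step of \cite{D}.

c) Iterating b) infinitely often gives a group for which no ordinal suffices.
To keep it amenable we space out the generators as in \cite{NN}, and use rapid
convergence of marked groups, in the spirit of \cite{KP,BZ}.

\section{Main results}

\begin{df}
An equivalence relation $R$ on a compact metrizable space $Y$ \emph{embeds
into $E_0$} if there is a continuous injection $h:Y\to\{0,1\}^\N$ such that
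$(x,y)\in R$ if and only if $(h(x),h(y))\in E_0$.
\end{df}

Let $\G$ be a second countable Hausdorff \'etale groupoid with unit space $X$,
and let $R_\G=\{(r(g),s(g))\mid g\in\G\}$ be its orbit relation.
A subgroupoid $K$ is \emph{elementary} if it is compact, open and principal
and contains $X$. We then regard $K$ as an equivalence relation.
Given $C\subset\G$, we call $x\in X$ \emph{$C$-interior} for $K$ if every
$g\in C$ with $s(g)=x$ belongs to $K$. The following is a rewording of
\cite[Definition 6.2]{M2}.

\begin{df}
The groupoid $\G$ is \emph{almost finite} if for every compact $C\subset\G$
and $\ep>0$ there is an elementary $K\subset\G$ such that, in each $K$-class,
the proportion of points which are not $C$-interior is less than $\ep$.
\end{df}

\begin{df}[\cite{GWY}]\label{dad}
An \'etale relation $R$ on $X$ has \emph{dynamic asymptotic dimension} at most
$d$ if, for every compact open $C\subset R$, there is a clopen cover
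$U_0,\dots,U_d$ of $X$ such that each $C\cap(U_i\times U_i)$ generates a
compact equivalence relation on $U_i$. We call $R$ \emph{locally finite
dimensional} if it is an increasing union of open subrelations, each of finite
dynamic asymptotic dimension.
\end{df}

\begin{ex}\label{groups}
Let $G$ be a countable group whose finitely generated subgroups are virtually
solvable of finite Pr\"ufer rank, or let $G=(\Z/2\Z)\wr\Z$. This includes all
countable abelian and locally nilpotent groups, groups of polynomial growth,
polycyclic groups and the Baumslag--Solitar groups $BS(1,n)$.
Let $G$ act freely on $X$. By \cite[Theorems 1.3 and 1.4]{CJMST}, the action of
each finitely generated subgroup has finite dynamic asymptotic dimension, and
$X$ can be partitioned into clopen towers with arbitrarily invariant shapes.
Thus the orbit relation is locally finite dimensional and almost finite.
\end{ex}

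\begin{ex}\label{tilings}
The relations in the main theorem of \cite{GMPS} are those induced by free
minimal $\R^d$-actions on flat Cantor transversals. They are almost finite and
have finite dynamic asymptotic dimension. We check this in the Appendix.
\end{ex}

Our positive results are the following. They are proved in Sections 4 and 5.

\begin{thm}\label{criterion}
Let $\G$ be almost finite, with $R_\G$ minimal. Then $R_\G$ is affable if and
only if it embeds into $E_0$.
\end{thm}

\begin{thm}\label{positive}
Every minimal, almost finite, locally finite dimensional \'etale relation on
$X$ is affable.
\end{thm}

Every free action of a countably infinite amenable group on $X$ is almost
finite, by \cite{GL} together with \cite{KS}. We use \cite{GL} only for the
next statement.

\begin{cor}\label{free}
A free minimal action of a countable amenable group on $X$ is affable if and
only if its orbit relation embeds into $E_0$.
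\end{cor}

Let $M(R)$ be the set of probability measures on $X$ which are invariant under
all homeomorphisms whose graphs lie in $R$. Let $D_m(X,R)$ be the quotient of
$C(X,\Z)$ by the functions having integral zero for all $\mu\in M(R)$, with
its natural order and order unit. By \cite[Theorem 2.3]{GPS1} (see also
\cite{P}), two minimal AF relations are orbit equivalent if and only if these
ordered groups with unit are isomorphic. A minimal action of an abelian group
is free modulo its kernel, so we obtain the following.

\begin{cor}
All minimal actions of countable abelian groups on $X$, and all free minimal
actions of the groups in Example \ref{groups}, are affable. Two relations which
arise from such actions, or are minimal and AF, are orbit equivalent if and
only if their invariants $D_m$ are isomorphic.
\end{cor}

The next theorem, proved in Section 8, shows that this classification does not
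extend to all amenable groups.

\begin{thm}\label{counter}
There is an amenable group $G$, generated by three involutions, with the
following property. Let $\Gamma=(\Z/2\Z)\wr(G\times\Z)$ act on
$X=\{0,1\}^{G\times\Z}$ by shifts and changes of finitely many coordinates.
Then this action is minimal and uniquely ergodic, and is free almost everywhere,
but it is not orbit equivalent to any \'etale relation. Moreover, the orbit
relation of $G$ on $X$ does not embed into $E_0$.
\end{thm}

The group $\Gamma$ is finitely generated and amenable, and the invariant of
its action is $\Z[1/2]$, the same as that of the dyadic odometer.

\section{Splitting and absorption along thin sets}

We write $R|Y=R\cap(Y\times Y)$, and $R\vee Q$ for the equivalence relation
generated by $R$ and $Q$. A closed set is \emph{$R$-thin} if it is null for all
$\mu\in M(R)$. For an \'etale relation $R$, an \emph{$R$-map} is a map
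$f:X\to X$ such that $x\mapsto(x,f(x))$ is a continuous map into $R$.
Compositions of $R$-maps are $R$-maps, and two $R$-maps agree on a clopen set.
The fibres of an $R$-map are the classes of a compact open subrelation.
We order $X$ by embedding it in $\R$. Choosing least points of finite classes
then produces $R$-maps.

We will often use the following observation. If $K\subset R$ is a compact open
subrelation and a Borel set occupies a proportion at most $\ep$ of every
$K$-class, then its measure is at most $\ep$ for all $\mu\in M(R)$.

When $A|Y$ is \'etale, the next proposition is contained in Matui's splitting
theorem \cite[Theorem 2.1]{M1}.

\begin{prop}\label{split}
Let $A$ be a minimal AF relation on $X$ and let $Y$ be a non-empty closed
$A$-thin set. There is a minimal AF relation $B\subset A$ such that
$M(B)=M(A)$, each $B$-class meets $Y$ at most once, and $A=B\vee(A|Y)$.
\end{prop}
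\begin{proof}
We construct compact open subrelations $A_n$ increasing to $A$, clopen sets
$U_n$ decreasing to $Y$, and $A_n$-maps $\pi_n:X\to U_n$, with the following
properties.
\begin{enumerate}
\item For $m\leq n$ and each $A_m$-class $D$, we have $\pi_n(D)\subset D$ if
$D$ meets $U_n$, and $\pi_n$ is constant on $D$ otherwise.
\item For $n\geq1$, the map $\pi_n$ factors through $\pi_{n-1}$.
\item For $n\geq1$, a proportion at least $n/(n+1)$ of each fibre of $\pi_n$
is covered by $A_{n-1}$-classes contained in that fibre.
\end{enumerate}
Let $A_0$ be the diagonal, $U_0=X$ and $\pi_0=\mathrm{id}$.

Suppose that stage $n-1$ is complete. Let $b$ bound the sizes of the
$A_{n-1}$-classes, and put $\ep=1/(b(nb+1))$. By compactness of $M(A)$, any
sufficiently small clopen neighbourhood $U_n\subset U_{n-1}$ of $Y$ has measure
less than $\ep$ for all $\mu\in M(A)$. If $A_n\supset A_{n-1}$ is sufficiently
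large, every $A_n$-class $D$ satisfies
\[
0<\#(D\cap U_n)<\ep\,\#D.
\]
The first inequality follows from minimality. The second holds because weak$*$
limits of uniform measures on classes of an exhausting sequence of subrelations
are $A$-invariant.

Call an $A_{n-1}$-class \emph{free} if it misses $U_n$. By the choice of $\ep$,
each $A_n$-class $D$ contains at least $nb\,\#(D\cap U_n)$ free classes.
Order them by their least points and deal them out cyclically to the points of
$D\cap U_n$, taken in increasing order. For $x$ in a free class, let $g(x)$ be
the point which received that class. For any other $x$, take the least $m$ such
that $A_m[x]$ meets $U_n$, and put $g(x)=\min(A_m[x]\cap U_n)$.
Then $g$ is an $A_n$-map. We set $\pi_n=g\circ\pi_{n-1}$.

Property (2) is clear. The fibre over $u\in U_n$ consists of at least $nb$ free
classes and a subset of $A_{n-1}[u]$, which gives (3). Property (1) is clear
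for $m=n$, so let $D$ be an $A_m$-class with $m<n$. If $D$ misses $U_{n-1}$,
then $\pi_{n-1}$ is constant on $D$. Otherwise $\pi_{n-1}(D)\subset D$. In this
case $g(D)\subset D$ if $D$ meets $U_n$, and $g$ is constant on $D$ if it does
not. This proves (1).

Let $B_n$ be the relation whose classes are the fibres of $\pi_n$.
By (2), $B=\bigcup_nB_n$ is an AF relation. By (3), every $B_n$-class contains
an $A_{n-1}$-class, so $B$ is minimal. If $\mu\in M(B)$, then (3) also gives
\[
\mu\{x\mid A_{n-1}[x]\subset B[x]\}\geq n/(n+1).
\]
These sets decrease with $n$. Hence $A[x]=B[x]$ for $\mu$-almost every $x$, and
$\mu\in M(A)$. By (1) with $m=0$, each $\pi_n$ fixes $Y$ pointwise, so distinct
points of $Y$ are not $B$-equivalent.

Finally, let $D$ be an $A_m$-class. For large $n$ we have $D\cap U_n=D\cap Y$.
If this set is empty, then $D$ lies in one $B$-class by (1). Otherwise each
$x\in D$ is $B$-equivalent to $\pi_n(x)\in D\cap Y$. Thus $A=B\vee(A|Y)$.
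\end{proof}

We need a special case of \cite[Lemma 4.15]{GPS2}; see
\cite[Theorem 4.1]{Me2} for another proof. The lemma there concerns closed,
thin, \'etale subsets. A closed set meeting each class of a minimal AF relation
at most once is of this kind, because the restricted relation is the diagonal
and all classes are infinite.

\begin{lem}[\cite{GPS2}]\label{extend}
Let $B$ be a minimal AF relation on $X$, and let $Y_1,Y_2$ be closed sets, each
meeting every $B$-class at most once. Then every homeomorphism $Y_1\to Y_2$
extends to a homeomorphism of $X$ carrying $B$ onto itself.
\end{lem}

\begin{thm}\label{absorb}
Let $A$ be a minimal AF relation on $X$ and let $Y$ be a non-empty closed
$A$-thin set. Let $Q\supset A|Y$ be any equivalence relation on $Y$ which embeds
into $E_0$. Then $A\vee Q$ is orbit equivalent to $A$.
\end{thm}
\begin{proof}
Represent $A$ as tail equivalence on a simple Bratteli diagram \cite{GPS2}.
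After telescoping, any two vertices on consecutive levels are joined by at
least three edges. Select one vertex on each level, and two edges between each
pair of consecutive selected vertices. The paths using only selected edges form
a closed set on which $A$ is a copy of $E_0$. Every invariant measure gives this
set measure at most $(2/3)^n$ for all $n$. Hence there are a closed $A$-thin set
$Y'$ and a homeomorphism $h:Y\to Y'$ carrying $Q$ onto $A|Y'$.

Apply Proposition \ref{split} to $Y$ and to $Y'$, obtaining $B$ and $B'$.
Since $M(B)=M(B')$, the classification of minimal AF relations gives a
homeomorphism $f$ carrying $B$ onto $B'$. By Lemma \ref{extend}, applied to
$B'$ and $h\circ f^{-1}:f(Y)\to Y'$, we may assume that $f|Y=h$.
Then $f$ carries $A\vee Q=B\vee Q$ onto $B'\vee(A|Y')=A$.
\end{proof}

\section{AF subrelations with thin boundary}

To apply Theorem \ref{absorb} we need a large AF subrelation. As in
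\cite{F,GMPS}, we obtain it by nesting finite relations. Since the absorption
theorem asks only that the boundary be thin, no control of its geometry is
required.

\begin{prop}\label{large}
Let $\G$ be almost finite, with $R=R_\G$ minimal. There are a minimal AF
relation $A\subset R$ and a non-empty closed $A$-thin set $Y$ such that
$R=A\vee(R|Y)$.
\end{prop}
\begin{proof}
Let $C_n\supset X$ be compact open sets increasing to $\G$. We construct
elementary subgroupoids $X=A_0\subset A_1\subset\cdots$ such that, in each
$A_n$-class, the proportion of points which are not $C_n$-interior is less than
$1/n$.

Suppose that $A_{n-1}$ is given, with classes of size at most $b$.
Put $\beta(x)=\min A_{n-1}[x]$ and let $\gamma_x\in A_{n-1}$ be the arrow from
$x$ to $\beta(x)$. Choose $K$ by almost finiteness for $C=A_{n-1}C_n$ and a
small $\ep$, and put
\[
A_n=\{g\in\G\mid\gamma_{r(g)}\,g\,\gamma_{s(g)}^{-1}\in K\}.
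\]
This is an elementary subgroupoid containing $A_{n-1}$. Its classes have the
form $\beta^{-1}(D)$, where $D$ is a $K$-class. Let $D^\circ$ be the set of
$C$-interior points of $D$. If $x\in D^\circ$, then $\gamma_x\in K$, and
$\gamma_{r(g)}g\in K$ for all $g\in C_n$ with source $x$. So $x$ lies in
$\beta^{-1}(D)$ and is $C_n$-interior for $A_n$. Also, $\beta(x)\in D^\circ$
implies $x\in D$. Hence every $x\in\beta^{-1}(D)\setminus D^\circ$ has $x$ or
$\beta(x)$ in $D\setminus D^\circ$. The proportion of such points is at most
$(b+1)\ep/(1-\ep)$, which is less than $1/n$ for small $\ep$.

Let $A=\bigcup_nA_n$, an AF relation. Given a non-empty open set $U$, for large
$n$ every point is the source of an arrow in $C_n$ with range in $U$. Each
$A_n$-class contains a $C_n$-interior point, and so meets $U$. Thus $A$ is
minimal. The set $\partial_n=s(C_n\setminus A)$ is closed, and it occupies a
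proportion less than $1/m$ of each $A_m$-class for $m\geq n$. Hence it is
$A$-thin.

Fix $x_0\in X$ and clopen neighbourhoods $V_n$ shrinking to $x_0$. By
minimality there are $A$-maps $f_n:X\to V_n$. The set
\[
Y=\{x_0\}\cup\bigcup_nf_n(\partial_n)
\]
is closed and $A$-thin. If $(x,y)\in R$ and $x,y$ are not $A$-equivalent, then
both lie in some $\partial_n$, so both are $A$-equivalent to points of $Y$.
Therefore $R=A\vee(R|Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
An AF relation embeds into $E_0$: represent it by a Bratteli diagram and code
the edges of each level by binary words of equal length. Hence affable relations
embed into $E_0$. Conversely, suppose that $R_\G$ embeds into $E_0$. Take $A$
and $Y$ from Proposition \ref{large} and apply Theorem \ref{absorb} with
$Q=R_\G|Y$.
\end{proof}

\section{Embedding into the tail relation}

It remains, for Theorem \ref{positive}, to embed locally finite dimensional
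relations into $E_0$. This is a continuous form of the union theorem
\cite[Theorem 1.10]{CJMST}. For free group actions it is due to Kang and Jackson
\cite[Theorems 2.23 and 2.35]{KJ}, following \cite{GJ,SS}. We give a short proof
for \'etale relations. The downward induction and the final coding go back to
Gao and Jackson \cite{GJ}.

\begin{lem}\label{maps}
Let $R$ be locally finite dimensional. There are $R$-maps
$f_1=\mathrm{id},f_2,f_3,\dots$ such that, for every $(x,y)\in R$, we have
$f_n(x)=f_n(y)$ for all large $n$.
\end{lem}
\begin{proof}
Write $R=\bigcup_jR^j$, where $R^j$ has dimension at most $d_j$, and put
$m_j=d_{j+1}+2$. We choose compact open symmetric sets $C_j\subset R^j$,
containing the diagonal and increasing to $R$, as follows. Given $C_j$, let
$\rho_j$ be the path metric of the graph $C_j$. Apply Definition \ref{dad} in
$R^j$ to $\{\rho_j\leq6m_j+2\}$, and call the resulting classes in $U_i$ the
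\emph{$j$-blocks of colour $i$}. Their $\rho_j$-diameters are bounded by some
$t_j$, and distinct $j$-blocks of the same colour are more than $6m_j+2$ apart.
We require that
\begin{equation}\label{scale}
C_{j+1}\supset\{\rho_j\leq2t_j+6m_j+2\}.
\end{equation}

We define $R$-maps $f_{j,n}$ for $j\leq n$, by induction on $n$ and downward
induction on $j$, so that the following holds.
\begin{itemize}
\item[$(*)$] For each $x$, the map $f_{j,l}$ is non-constant on the ball
$C_j[x]$ for at most $d_j+2$ values of $l\in[j,n]$.
\end{itemize}
Put $f_{n,n}=\mathrm{id}$, and let $j<n$. For a $j$-block $D$, let $k_n(D)$ be
the number of $l\in[j+1,n]$ such that $f_{j+1,l}$ is non-constant on
$C_{j+1}[\min D]$. By induction $k_n(D)\leq m_j$. For $x\in X$, let $D$ be the
$j$-block of least colour with $\rho_j(x,D)\leq3k_n(D)$, and put
\[
p_{j,n}(x)=\min D,\qquad f_{j,n}=f_{j+1,n}\circ p_{j,n}.
\]

To check $(*)$, suppose that $j<l\leq n$ and that $f_{j,l}$ is non-constant on
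$C_j[x]$. Among the blocks used to define $p_{j,l}$ on this ball, let $D$ have
the least colour. Some but not all points of the ball are within $3k_l(D)$ of
$D$, so
\[
3k_l(D)\leq\rho_j(x,D)\leq3k_l(D)+1.
\]
By \eqref{scale}, $p_{j,l}$ maps the ball into $C_{j+1}[\min D]$. Hence
$f_{j+1,l}$ is non-constant there, and $k_l(D)>k_{l-1}(D)$. These two facts
show that $x$ and $D$ determine $l$. At most one block of each colour is within
$3m_j+1$ of $x$. So there are at most $d_j+1$ such $l>j$, which proves $(*)$.

Put $f_n=f_{1,n}$, and let $(x,y)\in C_j$ and $n>j$. By \eqref{scale} and
induction, $p_{j,n}\circ\dots\circ p_{1,n}$ moves points by $\rho_j$-distance at
most $3m_j+t_j+1$. It therefore maps $x$ and $y$ into $C_{j+1}[x]$. By $(*)$,
$f_{j+1,n}$ is constant on this ball for all but finitely many $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Take $f_n$ as in Lemma \ref{maps}. Cover the compact set
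$\{(f_n(x),f_{n+1}(x))\mid x\in X\}\subset R$ by finitely many disjoint compact
open sets, each the graph of a homeomorphism between clopen sets. Let $c_n(x)$
be the piece containing $(f_n(x),f_{n+1}(x))$.

Fix a metric on $X$. For $m\leq n$, the values $c_m(x),\dots,c_{n-1}(x)$ single
out one of finitely many partial homeomorphisms, and it takes $f_n(x)$ to
$f_m(x)$. So we can choose the pieces at stage $n$ small enough that, for all
$m\leq n$, the points $f_m(x)$ and $f_m(y)$ are within $1/n$ whenever
$c_l(x)=c_l(y)$ for $m\leq l\leq n$.

If $c_l(x)=c_l(y)$ for all $l\geq m$, then $f_m(x)=f_m(y)$. Hence $(x,y)\in R$,
and $x=y$ if $m=1$. Conversely, $(x,y)\in R$ implies $c_l(x)=c_l(y)$ for large
$l$. Coding each $c_n$ in binary embeds $R$ into $E_0$, and
Theorem \ref{criterion} applies.
\end{proof}

\section{Towers of finite actions}

We now turn to the counterexample. In the rest of the paper
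\[
F=H_0*H_1,\qquad H_0=\langle a,b\rangle\cong(\Z/2\Z)^2,\qquad
H_1=\langle c\rangle\cong\Z/2\Z,
\]
and $S=\{a,b,c\}$. An \emph{edge} of an $F$-set $Y$ is a pair
$(y,s)\in Y\times S$. It starts at $y$ and joins $y$ to $sy$. Paths may use
edges in either direction.

Let $G$ be a quotient of $F$. A \emph{tower} for $G$ is a sequence
$\bY=(Y_0\leftarrow\dots\leftarrow Y_m)$ of finite $G$-sets and equivariant
surjections, where $Y_0$ is a point. (We take the underlying sets to be
hereditarily finite, so that the towers form a set.) An edge of $\bY$ means an
edge of $Y_m$. For $m\geq1$ we write $\bY'$ for the tower with $Y_m$ removed,
and $y'$, $e'$ for the images in $Y_{m-1}$ of a point $y$ and an edge $e$.

\begin{df}
A \emph{ranking} of $G$ assigns an ordinal $o(\bY,e)$ to each tower $\bY$ and
each of its edges $e$, so that the following hold whenever $m\geq1$.
\begin{itemize}
\item[(R1)] $o(\bY,e)\leq o(\bY',e')$. We call $e$ \emph{kept} if equality holds.
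\item[(R2)] No path of kept edges joins two distinct points of $Y_m$ which have
the same image in $Y_{m-1}$.
\end{itemize}
The \emph{height} of $o$ is the largest of its three values on the tower $(Y_0)$.
\end{df}

A ranking of $G$ restricts to a ranking, of the same height, of any quotient
of $G$.

\begin{prop}\label{obstruction}
Let $G$ act on $X=\{0,1\}^{G\times\Z}$ by $(gx)(h,n)=x(g^{-1}h,n)$.
Suppose that a continuous injection $\psi$ of $X$ into a Cantor set maps each
orbit into a class of an \'etale relation $R$. Then $G$ has a ranking.
\end{prop}
\begin{proof}
Let $C_n$ be compact symmetric sets containing the diagonal and increasing to
$R$. For $x\in X$ and $s\in S$ put
\[
\ell(x,s)=\min\{n\mid(\psi(x),\psi(sx))\in C_n\}.
\]
Each $C_n$ is compact in the product topology too, so $\ell(\cdot,s)$ is lower
semicontinuous. Write $x\equiv_n\tilde x$ if $x$ and $\tilde x$ agree on
$G\times(-\infty,n)$. These closed relations decrease to the diagonal.

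By induction on $m$ we attach to each tower an equivariant injection
$\iota_\bY:Y_m\to X$ and an integer $n(\bY)$, such that $\iota_\bY(y)$ vanishes
on $G\times[n(\bY),\infty)$ and
\begin{equation}\label{lsc}
x\equiv_{n(\bY)}\iota_\bY(y)\quad\Longrightarrow\quad
\ell(x,s)\geq\ell(\iota_\bY(y),s)\text{ for all }s\in S.
\end{equation}
By semicontinuity, \eqref{lsc} holds once $n(\bY)$ is large enough.
For $e=(y,s)$ we write $\ell(\bY,e)=\ell(\iota_\bY(y),s)$.

For $m=0$, map the point to the zero function. Let $m\geq1$ and
$Y_m=\{y_0,\dots,y_{p-1}\}$, and let $L$ be the maximum of $\ell(\bY',\cdot)$.
The diagonal is open in $R$, so the $p$-fold composition $C_L^p$ remains compact
when the diagonal is removed. Hence there is $k\geq n(\bY')$ such that
\begin{equation}\label{sep}
x\neq\tilde x,\ x\equiv_k\tilde x\quad\Longrightarrow\quad
(\psi(x),\psi(\tilde x))\notin C_L^p.
\end{equation}
Obtain $\iota_\bY(y)$ from $\iota_{\bY'}(y')$ by placing a $1$ at $(g,k+i)$
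whenever $g^{-1}y=y_i$. This map is injective and equivariant. Choose
$n(\bY)\geq k+p$ satisfying \eqref{lsc}.

By \eqref{lsc}, $\ell(\bY,e)\geq\ell(\bY',e')$. By \eqref{sep}, edges for which
equality holds cannot connect two distinct points with the same image.

Write $(\bZ,f)\prec(\bY,e)$ if $\bZ$ extends $\bY$, $f$ lies over $e$, and
$\ell(\bZ,f)>\ell(\bY,e)$. This relation is well founded. Indeed, along an
infinite descending chain the points $\iota_\bY(y)$ would converge to some $x$,
and \eqref{lsc} would give $\ell(x,s)=\infty$. Let $o$ be the rank function of
$\prec$. Everything below $(\bY,e)$ is also below $(\bY',e')$, which gives (R1).
If $e$ is kept then $\ell(\bY,e)=\ell(\bY',e')$, which gives (R2).
\end{proof}

\section{A Poincar\'e inequality}

In this section we build graphs of bounded degree from products of $N$ given
$F$-sets. They will have the property that, if $N$ colourings are all far from
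constant on a suitable window, then a single edge is cut by many of them.

There are constants $k\in\N$ and $\kappa>0$ such that every finite set $P$ of
even cardinality carries involutions $\tau_1,\dots,\tau_{k-1}$ with
\[
\#\{(p,j)\mid p\in U,\ \tau_jp\notin U\}\geq\kappa\min(\#U,\#(P\setminus U))
\quad\text{for all }U\subset P.
\]
For this, take a cubic expander \cite{B} and split its edges into matchings.
Summing over the colour classes of a colouring $\chi$ of $P$, we get
\begin{equation}\label{expander}
\Pr(\chi(p)\neq\chi(\tilde p))\leq
\kappa^{-1}\sum_{j<k}\Pr(\chi(p)\neq\chi(\tau_jp)),
\end{equation}
where $p$ and $\tilde p$ are independent and uniform in $P$.

Let $\sigma$ be a positive even integer, $N=\lfloor\sigma^{7/4}\rfloor$ and
$I=\Z/3\sigma\Z$. For $t=0,1$, let $\nu_t$ be the law of $t\sigma+u+v$, where
$u,v$ are independent and uniform in $\{0,\dots,\sigma-1\}$. Put
$I_0=\{0,\dots,\sigma-1\}$ and $I_1=\{2\sigma-1,\dots,3\sigma-1\}$. Then
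\[
\nu_t(I_t)\geq1/2,\qquad\nu_t(I_{1-t})=0,
\]
and $\nu_*=4\min(\nu_0,\nu_1)$ is a probability measure.

For an $F$-set $Y$ we define two kinds of permutations of $I\times Y$.
The four letters of $V=\{+,-,0,0'\}$ add $1,-1,0,0$, respectively, to the first
coordinate. Next, fix a surjective homomorphism $\theta:H_0\to H_1$. An element
$g\in H_0$ sends $(h,y)$ to $(h,gy)$ if $h\in I_0$, to $(h,\theta(g)y)$ if
$h\in I_1$, and to itself otherwise.

Given $F$-sets $Y_1,\dots,Y_N$, put
\[
P=V^N\sqcup H_0^N,\qquad Z=\prod_{i=1}^N(I\times Y_i).
\]
Each $p\in P$ permutes $Z$ coordinatewise. Let $\bar p$ be obtained from $p$ by
exchanging $+$ and $-$, with $\bar p=p$ for $p\in H_0^N$. Then $\bar p$ acts as
the inverse of $p$. We fix involutions of $P$ as above, and define $k$
involutions of $P\times Z$ by
\[
\tau_j(p,z)=(\tau_jp,z)\quad(j<k),\qquad\tau_k(p,z)=(\bar p,pz).
\]
A \emph{window} is a choice, for each $i$, of $t_i\in\{0,1\}$ and of an
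$H_{t_i}$-orbit $O_i\subset Y_i$. Writing $\mathsf{u}$ for uniform probability
measures, we associate with it
\[
W=\prod_i(I\times O_i),\qquad
\mu=\bigotimes_i(\nu_{t_i}\otimes\mathsf{u}_{O_i}).
\]

\begin{prop}\label{poincare}
For every $K\geq1$, the following holds for all sufficiently large even
$\sigma$, all $F$-sets $Y_1,\dots,Y_N$ and all windows.
Let $\chi_1,\dots,\chi_N$ be colourings of $P\times Z$, and put
\[
d(\xi,\eta)=\#\{i\mid\chi_i(\xi)\neq\chi_i(\eta)\}.
\]
Suppose that $d(\xi,\tau_j\xi)\leq K$ whenever $j\leq k$ and both $\xi$ and
$\tau_j\xi$ lie in $P\times W$. Then $\E\,d(\xi,\eta)<N/32$ for independent
$\xi,\eta$ with law $\mathsf{u}_P\otimes\mu$.
\end{prop}
\begin{proof}
Let $\delta(p,z)$ be the average of $d((p,z),(\tilde p,z))$ over
$\tilde p\in P$. Let $D(z,\tilde z)$ be the average of
$d((p,z),(\tilde p,\tilde z))$ over $p,\tilde p\in P$. Both are at most $N$, and
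$D$ satisfies the triangle inequality. By \eqref{expander}, for $z\in W$ the
average of $\delta(p,z)$ over $p$ is at most $kK/\kappa$. We have to bound
$\E D(z,\tilde z)$ for independent $z,\tilde z$ with law $\mu$.

Call a random pair $(p,z)\in P\times Z$ an \emph{admissible step} from $z$ to
$pz$ if
\begin{itemize}
\item $z$ has law $\mu$, and $(\bar p,pz)$ has the same law as $(p,z)$;
\item the law of $(p,z)$ has a density $\varphi$ with respect to
$\mathsf{u}_P\otimes\mu$, and $\E\,\varphi(p,z)^2\leq8$.
\end{itemize}
For such a step, splitting according to whether $\varphi\leq\sigma^{5/8}$ gives
\[
\E\,\delta(p,z)\leq\sigma^{5/8}kK/\kappa+8N\sigma^{-5/4}.
\]
Almost surely $D(z,pz)\leq\delta(p,z)+K+\delta(\bar p,pz)$. Hence
\begin{equation}\label{step}
\E D(z,pz)\leq c_0K\sigma^{5/8}
\end{equation}
for an absolute constant $c_0$. We will join two nearly independent samples of
$\mu$ by $O(\sigma\log\sigma)$ admissible steps. Write $z=(h_i,y_i)_i$.

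First we show that fewer than $4\sigma$ admissible steps can replace $(h_i)_i$
by an independent copy, leaving $(y_i)_i$ unchanged. Carry out the following
independently for each $i$. Write $h_i=t_i\sigma+u_i+v_i$, with $u_i,v_i$
independent and uniform. Write $u_i=\min(w_i,2\sigma-1-w_i)$, with $w_i$ uniform
in $\{0,\dots,2\sigma-1\}$. Independently choose
$J_i\subset\{1,\dots,2\sigma-1\}$, with $\#J_i$ uniform in
$\{0,\dots,2\sigma-1\}$ and $J_i$ uniform given its size. At time
$n=1,\dots,2\sigma-1$, add $1$ to $w_i$ modulo $2\sigma$ if $n\in J_i$.
Record the change in $u_i$ by a letter $p_i\in V$, tossing a fair coin between
$0$ and $0'$ if there is no change.

At any given time $w_i$ is uniform, and it moves with probability $1/2$,
independently of its value. Thus, given $u_i$, each of the letters $+$ and $-$
has probability $1/4$, except that $+$ is impossible when $u_i=\sigma-1$ and $-$
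is impossible when $u_i=0$. This transition is symmetric, so the first condition
for admissibility holds.

Let $m=m(h_i)$ be the number of pairs $(u_i,v_i)$ giving the value $h_i$.
At most one of them has $u_i=0$, and at most one has $u_i=\sigma-1$. So, given
$h_i$, each letter has probability $\varphi_i/4$ with $|\varphi_i-1|\leq1/m$.
The mean of $\varphi_i$ over the four letters is $1$. Hence the conditional
expectation of $\varphi_i^2$, which is the mean of $\varphi_i^3$, is at most
$1+4/m^2$. The value $h_i$ has probability $m/\sigma^2$, and each
$m\in\{1,\dots,\sigma\}$ occurs for at most two values of $h_i$. Therefore
\[
\E\,\varphi_i^2\leq1+8(1+\log\sigma)/\sigma^2.
\]
The density of the step is $\varphi=2\prod_i\varphi_i$ on $V^N\times Z$. Since
$N\leq\sigma^{7/4}$, we get $\E\,\varphi^2\leq8$ for large $\sigma$. So each
step is admissible. At the end $w_i$ has moved by the uniform amount $\#J_i$, and
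the new $u_i$ is uniform and independent of the starting data. Repeating this
with $v_i$ in place of $u_i$ completes the replacement of $(h_i)_i$.

Next, let $p$ be uniform in $H_0^N$ and independent of $z$. Since
$\nu_t(I_{1-t})=0$, every such $p$ preserves $\mu$. So this step is admissible,
with density $2$ on $H_0^N\times Z$. It replaces $y_i$ by an independent uniform
point of $O_i$ whenever $h_i\in I_{t_i}$.

A \emph{round} consists of a replacement of $(h_i)_i$ followed by one step of
this second kind. Starting from $z$, perform $\lceil2\log_2N\rceil$ rounds. Each
round resamples a given $y_i$ with probability at least $1/2$, independently of
the other rounds. So all the $y_i$ are resampled, except with probability at
most $1/N$. Resample any remaining ones at the end. The resulting point
$\tilde z$ has law $\mu$ and is independent of $z$. By \eqref{step},
\[
\E D(z,\tilde z)\leq1+4\sigma\lceil2\log_2N\rceil c_0K\sigma^{5/8}
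=O(K\sigma^{13/8}\log\sigma).
\]
This is less than $N/32$ for large $\sigma$, because $13/8<7/4$.
\end{proof}

\section{An amenable group without a ranking}

We first turn the $k$ involutions of Section 7 into an action of $F$.
Let $L\geq1$ and $T=\Z/2kL\Z$. On $T\times P\times Z$, the generator $a$
exchanges the positions $2n$ and $2n+1$ of $T$, and $c$ exchanges $2n+1$ and
$2n+2$. Neither changes the other coordinates. The generator $b$ fixes the
position. It acts on $P\times Z$ by $\tau_j$ at the positions $2jL$ and $2jL+1$,
for $1\leq j\leq k$, and trivially at all other positions. These are involutions
and $a$ commutes with $b$, so we have an action of $F$. Forgetting the last
factors gives quotient $F$-sets
\[
\Omega_i=T\times P\times\prod_{j\leq i}(I\times Y_j),\qquad0\leq i\leq N.
\]

Put $\Theta=T\times P\times I^N$. Each $w\in F$ acts on $\Omega_N$ by a formula
\[
w(\zeta,y_1,\dots,y_N)=(w\zeta,w_{\zeta,1}y_1,\dots,w_{\zeta,N}y_N),
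\qquad\zeta\in\Theta,
\]
where the \emph{sections} $w_{\zeta,i}\in F$ do not depend on the sets $Y_i$.
For a normal subgroup $M$ of $F$, let $\Phi_{L,\sigma}(M)$ be the set of $w$
which fix $\Theta$ pointwise and have all their sections in $M$. It is the
kernel of the action when every $Y_i$ is $F/M$. We note two consequences.
\begin{itemize}
\item If $M$ acts trivially on $Y_1,\dots,Y_i$, then $\Phi_{L,\sigma}(M)$ acts
trivially on $\Omega_i$.
\item If $F/M$ is amenable then so is $F/\Phi_{L,\sigma}(M)$, since a subgroup
of finite index embeds in a finite power of $F/M$.
\end{itemize}

\begin{lem}\label{slow}
There is a normal subgroup $M_\infty$ of $F$, with $F/M_\infty$ solvable, such
that each $w\in M_\infty$ lies in $\Phi_{L,\sigma}(\{1\})$ for all sufficiently
large $L$ and all $\sigma$.
\end{lem}
\begin{proof}
The elements $gbg^{-1}$, $g\in\langle a,c\rangle$, generate a normal subgroup
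with dihedral quotient. Let $M_\infty$ be its commutator subgroup. Any
$w\in M_\infty$ lies in the commutator subgroup of the group generated by those
$gbg^{-1}$ with $g$ of length at most some $n$. These elements fix the position
in $T$. If $L>n$, then at each position they all act by powers of a single
$\tau_j$. So their actions commute, and $w$ acts trivially.
\end{proof}

In the next proof $\oplus$ denotes the natural (Hessenberg) sum of ordinals.
It is strictly increasing in each argument, and the ordinals below
$\omega^\beta$ are closed under it.

\begin{prop}\label{amplify}
For all integers $L,K\geq1$ there is $\sigma$ with the following property.
Let $M$ be a normal subgroup of $F$, and let $\alpha=\omega^\beta$ for an ordinal
$\beta$. If $F/M$ has no ranking of height less than $\alpha$, then
$F/\Phi_{L,\sigma}(M)$ has no ranking of height less than $\alpha\cdot K$.
\end{prop}
\begin{proof}
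Take $\sigma$ from Proposition \ref{poincare} for the constant $(4kL+1)K$.
Suppose that $o$ is a ranking of $F/\Phi_{L,\sigma}(M)$ of height less than
$\alpha\cdot K$. Write $o=\alpha\cdot q+r$, with $q\in\{0,\dots,K-1\}$ and
$r<\alpha$. By (R1), $q$ does not increase when an edge is lifted.

For $i=1,\dots,N$ we will choose a finite $F/M$-set $Y_i$, an index $t_i$, an
$H_{t_i}$-orbit $O_i\subset Y_i$, a tower $\bO_i$ ending in $\Omega_i$ and
extending $\bO_{i-1}$, and a colouring $\chi_i$ of $\Omega_i$. We start from
$\bO_0=(\text{point}\leftarrow\Omega_0)$. Let $\lambda_i$ be the probability
measure on $\Omega_i$ which is concentrated at the position $0\in T$ and is given
there by $\mathsf{u}_P\otimes\bigotimes_{j\leq i}(\nu_{t_j}\otimes
\mathsf{u}_{O_j})$. We require the following.
\begin{enumerate}
\item Each colour class of $\chi_i$ has $\lambda_i$-measure at most $31/32$.
\item Let $e$ be an edge of $\Omega_i$ starting at a point whose
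$Y_i$-coordinate is in $O_i$. If its ends have different colours under $\chi_i$,
then $q(\bO_i,e)<q(\bO_{i-1},\bar e)$, where $\bar e$ is the image of $e$ in
$\Omega_{i-1}$.
\end{enumerate}

Suppose that stage $i-1$ is complete, and put $\Xi=\Omega_{i-1}\times I$. For any
$F/M$-set $Y$ we regard $\Xi\times Y$ as the $F$-set $\Omega_i$ with $Y_i=Y$.
A tower $\bZ=(Z_0\leftarrow\dots\leftarrow Z_m)$ for $F/M$ then gives a tower
$\bZ^*$, consisting of $\bO_{i-1}$ followed by
$\Xi\times Z_0\leftarrow\dots\leftarrow\Xi\times Z_m$. Call an edge $e$ of
$\bZ^*$ \emph{light} if $q(\bZ^*,e)=q(\bO_{i-1},\bar e)$. Put
$\tilde r(\bZ^*,e)=r(\bZ^*,e)$ if $e$ is light, and $\tilde r(\bZ^*,e)=0$
otherwise. The image of a light edge is light, so $\tilde r$ does not increase
when an edge is lifted.

For $s\in S$, let $H(s)$ be the factor $H_0$ or $H_1$ containing $s$. Define
\[
\hat o(\bZ,(z,s))=
\bigoplus_{(\xi,g,\tilde s)\in\Xi\times H(s)\times S}
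\tilde r\bigl(\bZ^*,((\xi,gz),\tilde s)\bigr).
\]
The index set is finite and does not depend on $\bZ$ or $z$. Hence $\hat o$
satisfies (R1) and takes values less than $\alpha$. If $(z,s)$ is kept for
$\hat o$, then no summand has decreased, and so
\begin{equation}\label{light}
\text{every light edge starting in }\Xi\times H(s)z\text{ is kept for }o.
\end{equation}

By hypothesis $\hat o$ is not a ranking, so (R2) fails. Thus there are a tower
$\bZ$ and distinct points $z_1,z_2\in Z_m$, with the same image in $Z_{m-1}$,
which are joined by a path of edges kept for $\hat o$. Put $Y_i=Z_m$ and
$\bO_i=\bZ^*$. Let $\chi_i$ colour $\Omega_i=\Xi\times Y_i$ by the connected
components of the graph of edges kept for $o$. By (R2) for $o$,
\begin{equation}\label{differ}
\chi_i(\xi,z_1)\neq\chi_i(\xi,z_2)\quad\text{for all }\xi\in\Xi.
\end{equation}

Give $\Xi$ the measure $\lambda=\lambda_{i-1}\otimes\nu_*$. Say that a colour is
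\emph{dominant} at $z\in Y_i$ if $\chi_i(\cdot,z)$ takes that colour on a set of
$\lambda$-measure greater than $1/2$. Each point has at most one dominant colour.
By \eqref{differ}, no colour is dominant at both $z_1$ and $z_2$. So the path
contains an edge $(z,s)$ such that no colour is dominant at both $z$ and $sz$.
Define $t_i$ and $O_i$ by $H_{t_i}=H(s)$ and $O_i=H(s)z$.

Since $\nu_{t_i}\geq\nu_*/4$ and $\#O_i\leq4$, the restrictions of $\lambda_i$
to $\Xi\times\{z\}$ and to $\Xi\times\{sz\}$ are both at least $\lambda/16$. So
the complement of each colour class has $\lambda_i$-measure at least $1/32$,
which is (1). An edge as in (2) is not kept for $o$. By \eqref{light} it is not
light, which is (2). This completes the induction.

Pull all the colourings back to $\Omega_N$. Let $d$ count the colourings which
distinguish two points, and let $W$ and $\mu$ belong to the window
$(t_i,O_i)_i$. As $q$ takes at most $K$ values, (2) shows that the ends of any
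edge starting in $T\times P\times W$ are at $d$-distance less than $K$.
If $\xi$ and $\tau_j\xi$ lie in $P\times W$, we can go from $(0,\xi)$ to
$(0,\tau_j\xi)$ by moving to the position $2jL$, applying $b$, and moving back.
This path stays in $T\times P\times W$ and has at most $4kL+1$ edges.

Thus Proposition \ref{poincare} applies to the colourings restricted to
$\{0\}\times P\times Z$. It shows that two independent samples of $\lambda_N$
have expected distance less than $N/32$. By (1), however, each $\chi_i$
distinguishes them with probability at least $1/32$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
We choose integers $L_n$ inductively for $n\geq1$. Given $L_n$, take $\sigma_n$
from Proposition \ref{amplify} with $L=L_n$ and $K=n$, and put
\[
\Phi_n=\Phi_{L_n,\sigma_n},\qquad\Psi_n(M)=M\cap\Phi_n(M).
\]
The operation $\Psi_n$ on normal subgroups commutes with intersections and
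preserves amenability of the quotient.

Suppose that $L_1,\dots,L_{n-1}$ have been chosen, and write
$\Psi=\Psi_1\circ\dots\circ\Psi_{n-1}$. The group $F/\Psi(M_\infty)$ is amenable.
So there is a finitely supported probability measure $\eta_n$ on $F$ whose image
in this group is moved by less than $1/n$ in $\ell^1$ by each $s\in S$. The same
estimate holds in any quotient of $F$ in which a certain finite subset of
$\Psi(M_\infty)$ is trivial. Moreover, an element of $\Psi(M_\infty)$ belongs to
$\Psi(M)$ as soon as $M$ contains that element and its iterated sections, which
are finitely many elements of $M_\infty$. Hence there is a finite set
$\Sigma_n\subset M_\infty$ such that the estimate for $\eta_n$ holds in
$F/\Psi(M)$ for every normal subgroup $M\supset\Sigma_n$. By Lemma \ref{slow} we
can choose $L_n$ so that
\begin{equation}\label{choice}
\Sigma_1\cup\dots\cup\Sigma_n\subset\Phi_n(\{1\}).
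\end{equation}

Now define
\[
M_n=\bigcap_{m\geq n}\Psi_n\circ\dots\circ\Psi_m(F),\qquad G=F/M_1.
\]
Then $M_n=\Psi_n(M_{n+1})$. By \eqref{choice}, $M_n\supset\Sigma_n$. Since
$M_1=\Psi_1\circ\dots\circ\Psi_{n-1}(M_n)$, the image of $\eta_n$ in $G$ is
$1/n$-invariant under $S$ for every $n$. Therefore $G$ is amenable.

We claim that, for all $n$ and all ordinals $\beta$, the group $F/M_n$ has no
ranking of height less than $\omega^\beta$. We use induction on $\beta$,
simultaneously for all $n$. A ranking of height $0$ keeps every edge. This
contradicts (R2), because $F/M_n$ acts transitively on $\Z/2kL_n\Z$. So the claim
holds for $\beta=0$, and limit stages are immediate. Suppose that it holds for
$\beta$, and that $F/M_n$ has a ranking of height less than $\omega^{\beta+1}$.
The height is less than $\omega^\beta\cdot m$ for some $m\geq n$. As
\[
M_n\subset M_m\subset\Phi_m(M_{m+1}),
\]
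the ranking restricts to $F/\Phi_m(M_{m+1})$. This contradicts
Proposition \ref{amplify} and the induction hypothesis for $F/M_{m+1}$.

Thus $G$ has no ranking. By Proposition \ref{obstruction}, no continuous
injection of $X=\{0,1\}^{G\times\Z}$ into a Cantor set maps the $G$-orbits into
classes of an \'etale relation. In particular, the orbit relation of $G$ does not
embed into $E_0$. The orbit relation of $\Gamma$ contains that of $G$, so it is
not orbit equivalent to an \'etale relation.

The subgroup $\bigoplus_{G\times\Z}\Z/2\Z$ of $\Gamma$ acts freely and minimally.
Its only invariant probability measure is the uniform Bernoulli measure, which is
$\Gamma$-invariant. If $\gamma\in\Gamma$ has image $g\neq1$ in $G\times\Z$, then
$\gamma x=x$ prescribes $x(h)+x(g^{-1}h)$ modulo $2$ for every $h\in G\times\Z$.
There are infinitely many disjoint pairs $\{h,g^{-1}h\}$, so the fixed points of
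$\gamma$ form a null set. This completes the proof.
\end{proof}

\appendix
\section*{Appendix\quad Two remarks on almost finiteness}

We first verify Example \ref{tilings}. In each $\R^d$-orbit, the transversal $X$
is uniformly discrete and relatively dense. A compact subset of the relation
involves only translations of length at most some $r$. Let $M>r$ be large.
By \cite[Lemma 4.4]{GMPS} there is a clopen set $U\subset X$ whose points in each
orbit are at least $M$ apart and come within $2M$ of every point of the orbit.
Send each point of $X$ to the nearest point of $U$ in its orbit, breaking ties
lexicographically. The fibres form a compact open subrelation.

Up to boundary points, each fibre is the part of $X$ in a convex Voronoi cell
which contains a ball of radius $M/2$ and lies in a ball of radius $2M$. So a
fibre has at least a constant times $M^d$ points, and only $O(M^{d-1})$ of them
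are within $r$ of the boundary of the cell. This proves almost finiteness.
A ball of radius $5M$ contains at most $11^d$ points of $U$. Colouring greedily
along a fine clopen partition, we obtain a clopen colouring of $U$ with $11^d$
colours in which distinct points less than $5M$ apart have different colours.
Pulling it back to $X$ shows that the dynamic asymptotic dimension is less than
$11^d$.

Secondly, the transformation groupoid of the action in Theorem \ref{counter} is
almost finite, so the embedding condition in Theorem \ref{criterion} is not
automatic. The argument is that of \cite{KS}. Let $0<\ep<1/4$. Since the action
is free almost everywhere, the Rohlin lemma of \cite{OW2} gives finitely many
disjoint measurable towers, with arbitrarily invariant shapes, which cover
measure more than $1-\ep$. Shrink their bases to closed sets and then enlarge
these slightly to clopen sets. We obtain disjoint clopen towers whose complement
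has measure less than $2\ep$.

In each tower, mark a proportion between $4\ep$ and $5\ep$ of the levels.
The marked set has larger measure than the complement of the towers. Both sets
are unions of cylinders over one finite set of coordinates, so finite changes of
coordinates map the complement injectively into the marked set. These arrows,
together with the towers, generate an elementary subgroupoid. Each of its classes
is a tower class enlarged by a proportion at most $5\ep$, as required.

\end{document}
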